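\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\title{The scaling limit of explosive critical first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Critical first passage percolation can reach infinity in finite time. We find the scaling limit of this explosion on the triangular lattice, for every weight distribution that is regularly varying with positive index above its atom at zero. Rescaled passage times converge to an explicit random metric on the clusters of continuum percolation, and geodesics converge to finite chains of touching clusters. We deduce a second-order limit law for point-to-point passage times, a self-similar limit for the ball just before it becomes infinite, and a limit law for the time left until the explosion. We compute both tail exponents of this law, and find a phase transition in the upper one. For the critical frog model on $\ZZ^2$, we prove that the radius at time $s$ before the explosion is comparable to the correlation length of percolation at $1/2+s$.
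\end{abstract}

\maketitle

\section{Introduction}

This paper describes what a critical growth process looks like as it explodes. The processes we consider cross the clusters of critical percolation instantly, and are delayed only when passing from one cluster to the next. Large clusters touch in many places, so the delays shrink as the process grows, and their sum can be finite. Earlier work decides whether this happens. We ask how it happens: how fast the process blows up, what shape it takes, and which route it follows.

Our main model is \emph{critical first passage percolation} on the triangular lattice $\TT$. Give the sites independent uniform$(0,1)$ labels $\omega_v$ and weights $t_v=F^{-1}(\omega_v)$. Here $F$ is a distribution function with $F(0-)=0$ and $F(0)=1/2$, and $F^{-1}(y)=\inf\{x\colon F(x)\ge y\}$. Sites of weight zero are \emph{open}, the others are \emph{closed}, and a \emph{cluster} is a connected component of open sites. The passage time $T(A,A')$ is the infimum of the total weight of a path from $A$ to $A'$. We measure distances and diameters in the supremum norm, write $B(z,r)$ for the box of radius $r$ about $z$, and put $B(r)=B(0,r)$. Set
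$$T_n=T(0,B(n)^c),\qquad T(A,\infty)=\lim_{n\to\infty}T(A,B(n)^c),\qquad \rho(v)=T(v,\infty),\qquad \rho=\rho(0).$$
The ball $\xi_t=\{v\colon T(0,v)\le t\}$ \emph{explodes} if $\rho<\infty$.

For Bernoulli weights in the plane, Chayes, Chayes, and Durrett \cite{CCD} showed that $T_n$ has order $\log n$. Kesten and Zhang \cite{KZ} proved a central limit theorem. Yao \cite{Yao} found the exact constant on $\TT$, and Damron, Hanson, and Lam \cite{DHL} extended it to general weights. Zhang \cite{Zhang} discovered that explosions occur when $F(x)=1/2+x^a$ and $a$ is small. Damron, Lam, and Wang \cite{DLW} then proved that $\rho<\infty$ exactly when $\sum_k F^{-1}(1/2+2^{-k})<\infty$. To our knowledge, no scaling limit has been obtained in the explosive regime.

Junge \cite{Junge} connected this subject to $A+B\to2A$ dynamics, motivated by a question in \cite{BMF} about the Brownian frog model. In his \emph{critical frog model} on $\ZZ^2$, each vertex starts with $N$ sleeping frogs. The frogs in the critical bond percolation cluster of the origin are woken at time zero. Awake frogs perform independent rate-one simple random walks. A visit to any cluster \emph{activates} all of its vertices and wakes their frogs. Junge proved that this process explodes when $N\ge4$.

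Our results are planar, and the scaling limit needs the conformal invariance available on $\TT$. We do not settle the questions in \cite{Junge} about oriented and higher-dimensional lattices. For the frog model we obtain the order of the blow-up, but not a limit law.

\subsection{Results}

Let $\psi(u)=F^{-1}(1/2+u)$. We assume throughout that, for some $a\in(0,\infty)$,
\begin{equation}\label{eq:rv}
\lim_{u\downarrow0}\frac{\psi(\lambda u)}{\psi(u)}=\lambda^{1/a}\qquad\text{for all }\lambda>0.
\end{equation}
This includes Zhang's distributions for every $a$. It also includes exponential weights on the closed sites, for which $a=1$. Let $\pi_4(n)$ be the critical probability of four alternating arms from the neighbors of $0$ to $\partial B(n)$, and define
$$r_n=\frac1{n^2\pi_4(n)},\qquad b_n=\psi(r_n),\qquad \sigma=\frac3{4a}.$$
Thus $r_n$ is the width of the critical window at scale $n$, and $b_n=n^{-\sigma+o(1)}$. The scale $n$ need not be an integer.

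The limit is built from the countable family $\CC$ of clusters of continuum percolation and from the pivotal measure of Garban, Pete, and Schramm. Both are recalled in Section \ref{sec:inputs}. For distinct $C,C'\in\CC$, let $\mu(C,C')$ be the pivotal measure of $C\cap C'$, as defined at \eqref{eq:mu}. Take independent unit exponential variables $E_{CC'}$, one for each unordered pair, and set
$$W(C,C')=\left(\frac{E_{CC'}}{2\mu(C,C')}\right)^{1/a}\in(0,\infty].$$
Define
$$D(C,C')=\inf\sum_{i=1}^kW(C_{i-1},C_i),\qquad D(C,\infty)=\sup_{R}\ \inf_{C'\not\subset B(R)}D(C,C'),$$
where the first infimum is over finite chains $C=C_0,C_1,\dots,C_k=C'$ in $\CC$.

We state convergence in terms of a coupling. Along any sequence $n\to\infty$, we use one copy of the model for each $n$. These are coupled so that each $C\in\CC$ is the Hausdorff limit of $C^n/n$ for a cluster $C^n$, and every macroscopic cluster arises in this way.

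\begin{thm}\label{thm:metric}
Almost surely, $D$ is a finite metric on $\CC$, each $D(C,\infty)$ is finite, and any two clusters are joined by a unique optimal chain. The coupling can be chosen so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item For $C,C'\in\CC$, we have $T(C^n,C'^n)/b_n\to D(C,C')$ and $T(C^n,\infty)/b_n\to D(C,\infty)$ in probability.
\item Let $C_0,\dots,C_k$ be the optimal chain from $C$ to $C'$. With probability tending to one, every geodesic from $C^n$ to $C'^n$ passes through exactly $C_0^n,\dots,C_k^n$, in this order, with one closed site between consecutive clusters.
\end{enumerate}
The law of $(\CC,D)$ is unchanged when space is dilated by $c>0$ and distances are multiplied by $c^{-\sigma}$.
\end{thm}

The pivotal measure is conformally covariant with exponent $3/4$ \cite[Theorem 6.1]{GPS13}. One can realize $E_{CC'}/2\mu(C,C')$ as the lowest point of a Poisson process over $C\cap C'$. A conformal map $f$ then multiplies the cost of a junction at $z$ by $|f'(z)|^{-\sigma}$. We will not use this.

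A typical site pays a time of order one to leave its own neighborhood, which is much more than $b_n$. Subtracting the explosion time removes this cost and reveals the limit. For $x\in\mathbb R^2$, let $x_n$ be a site nearest to $nx$.

\begin{thm}\label{thm:explosion}
In the coupling of Theorem \ref{thm:metric}, there are random variables $Z(x,y)$ and random compact sets $\BB_u$, determined by $(\CC,D)$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item For $x\ne y$, we have $\big(\rho(x_n)+\rho(y_n)-T(x_n,y_n)\big)/b_n\to Z(x,y)$ in probability.
\item For $u>0$, we have $n^{-1}\xi_{\rho-ub_n}\to\BB_u$ in probability in the Hausdorff metric. For $c>0$, the processes $(\BB_{cu})_{u>0}$ and $(c^{-4a/3}\BB_u)_{u>0}$ have the same finite-dimensional distributions.
\item $(\rho-T_n)/b_n$ converges in distribution to $\RR=\big(\max_{z\in\BB_1}|z|\big)^\sigma$.
\end{enumerate}
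\end{thm}

So the ball blows up like $(\rho-t)^{-4a/3}$, up to a slowly varying factor, with a random self-similar profile. Next we describe the law of the remaining time.

\begin{thm}\label{thm:tails}
We have $P(\RR\le t)=t^{5a/36+o(1)}$ as $t\to0$. As $t\to\infty$,
$$P(\RR>t)=\exp\big(-t^{\kappa+o(1)}\big),\qquad \kappa=\begin{cases}4a/3,& a\le3/4,\\ 8a/(4a+3),& a\ge3/4.\end{cases}$$
If $a>3/4$, then $-\log P(\RR>t)$ is bounded above and below by constant multiples of $t^\kappa$ for large $t$.
\end{thm}

The transition comes from two ways of delaying the explosion. For $a<3/4$ it is cheaper to build one very heavy circuit. For $a>3/4$ it is cheaper to build many lighter ones. The first regime matches the tail exponent $4/3$ for the threshold of a crossing event (see \cite{AS}). As $a\to\infty$, the second approaches the exponent $2$ for the number of spanning clusters \cite{Aiz}.

Some of our estimates do not need conformal invariance, and these give the blow-up rate of the frog model. Let $\tau_n$ be the first time a vertex outside $B(n)$ is activated, and let $\tau_\infty=\lim\tau_n$.

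\begin{thm}\label{thm:frog}
Consider the critical frog model on $\ZZ^2$ with any $N\ge1$, and define $r_n$ using bond percolation on $\ZZ^2$. For every $\eta>0$ there is $M$ such that, for all large $n$,
$$P\big(r_n/M\le\tau_\infty-\tau_n\le Mr_n\big)\ge1-\eta.$$
\end{thm}

By Kesten's scaling relation, this says that the radius at time $\tau_\infty-s$ is of the order of the correlation length at $1/2+s$.

The main step in Theorem \ref{thm:metric} is to show that geodesics do not use small clusters. Every closed site on a geodesic has a label in the critical window and four long arms, and such sites are far apart. This idea comes from the stability arguments of Garban, Pete, and Schramm for near-critical percolation and the minimal spanning tree \cite{GPS18a,GPS18b}. The latter paper also works with graphs of clusters joined by labeled pivotal sites, although there only the order of the labels matters. Bounding a passage time by a count of four-arm sites follows \cite{DLW}. The upper tail in Theorem \ref{thm:tails} comes from a recursion that repeatedly improves a stretched exponential bound.

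\subsection{Near-critical percolation}\label{sec:inputs}

Call $v$ \emph{$u$-open} if $\omega_v\le1/2+u$, and \emph{$u$-closed} otherwise. Let $\pi_1(k,l)$ and $\pi_4(k,l)$ be the critical probabilities of one open arm, and of four alternating arms, across $B(l)\setminus B(k)$. Let $\WW_u(v;k,l)$ be the event that $B(v,l)\setminus B(v,k)$ is crossed by four disjoint paths that are alternately $u$-open and closed. We write $\WW_u(v;l)$ when the paths start at neighbors of $v$. This event does not depend on $\omega_v$.

We use the following known results. In them $m$ and $n$ exceed a large constant $m_0$. As usual, we ignore the rounding of rectangles to the lattice.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} We have $\pi_4(k)\pi_4(k,l)\asymp\pi_4(l)$ \cite{Kes,Nolin}, and $r_{kn}/r_n\to k^{-3/4}$ as $n\to\infty$ \cite[Proposition 4.9]{GPS13}. Also $\pi_1(n,kn)=k^{-5/48+o(1)}$ as $k\to\infty$, uniformly in large $n$ \cite{LSW}.
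\item\label{P2} The correlation length at $1/2+r_m$ has order $m$ \cite{Kes,Nolin}. In detail, fix an aspect ratio. A rectangle of width at most $m$ has an open long crossing with probability at least $c$, and an $r_m$-closed one with probability at least $c$. For $k\ge1$, a rectangle of width $km$ has an $r_m$-open long crossing with probability at least $1-Ce^{-ck}$. The annulus $B(m)\setminus B(l)$ has an $r_m$-open arm with probability at most $C\pi_1(l,m)$.
\item\label{P3} For each $\Lambda$ there is $C$ such that $P(\WW_{\Lambda r_m}(v;k,l))\le C\pi_4(k,l)$ and $P(\WW_{\Lambda r_m}(v;l))\le C\pi_4(l)$ for $k\le l\le m$. See \cite[Lemma 8.4]{GPS18a}, and \cite[Lemma 6.3]{DSV} for the second bound on $\ZZ^2$.
\item\label{P4} There is a countable family $\CC$ of compact connected sets with the following property \cite{CN,CCK}. The subfamily $\CC_{\epsilon,R}$ of members contained in $B(R)$ with diameter greater than $\epsilon$ is finite. It is the limit, member by member in the Hausdorff metric, of the corresponding family of clusters rescaled by $1/n$.
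\item\label{P5} For a square $q$, let $3q$ be the concentric square with three times the side. Put mass $r_n$ at $v/n$ for each site $v\in nq$ with four alternating arms from its neighbors to the boundary of $n(3q)$. This measure converges weakly in distribution to a finite measure $\mu^q$ \cite[Theorem 1.1]{GPS13}.
\end{enumerate}

The convergences in \ref{P4} and \ref{P5} hold jointly with convergence to the Schramm--Smirnov limit \cite{SS}, and both limits are measurable functions of that limit. They therefore hold jointly with each other. We fix a sequence $n\to\infty$ and a Skorokhod coupling in which they hold almost surely, for rational parameters. This defines the clusters $C^n$. By \ref{P2}, almost surely every box contains a member of $\CC$, and no member contains a given point.

By \ref{P1} and \eqref{eq:rv}, we have $b_{kn}/b_n\to k^{-\sigma}$. Potter's bounds for regularly varying functions give $0<\alpha<\alpha'$ such that
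\begin{equation}\label{eq:potter}
ck^{-\alpha'}\le\frac{b_{kn}}{b_n},\ \frac{r_{kn}}{r_n}\le Ck^{-\alpha}\qquad\text{for }k\ge1,\ n\ge m_0.
\end{equation}

We often use that an open circuit costs nothing. If $K$ is an open circuit, $A$ lies inside it, and $A'$ lies outside it or equals $\infty$, then
\begin{equation}\label{eq:circuit}
T(A,A')=T(A,K)+T(K,A').
\end{equation}
Similarly, a path between two sets inside $K$ can be shortcut along $K$. Hence geodesics between finite sets exist, and their closed sites lie inside any open circuit surrounding both sets.

\subsection{Organization}
Section \ref{sec:crossing} bounds crossing times. Theorems \ref{thm:metric}, \ref{thm:explosion}, \ref{thm:tails}, and \ref{thm:frog} are proved in Sections \ref{sec:metric}, \ref{sec:explosion}, \ref{sec:tails}, and \ref{sec:frog}, respectively.

\section{Crossing times}\label{sec:crossing}

We begin with a deterministic observation. Let $A$ and $A'$ be connected subsets of a set $U$ of sites. A set $Y\subset U$ of closed sites \emph{links} $A$ and $A'$ in $U$ if they are joined by a path in $U$ whose sites are all open or in $A\cup A'\cup Y$. Closed sites have positive weight. So the closed sites of a geodesic from $A$ to $A'$, apart from its endpoints, form a minimal linking set in $\TT$.

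\begin{lemma}\label{lem:arms}
Let $Y$ be a minimal set linking $A$ and $A'$ in $U$, and suppose that all sites of $A\cup A'\cup Y$ are $u$-open. Let $v\in Y$. If $B(v,l+1)\subset U$ and neither $A$ nor $A'$ is contained in $B(v,l)$, then $\WW_u(v;l)$ occurs.
\end{lemma}

\begin{proof}
Let $G$ consist of $A\cup A'\cup Y$ and the open sites of $U$. By minimality, $A$ and $A'$ lie in different components of $G\setminus\{v\}$. Both components contain a neighbor of $v$ and leave $B(v,l)$, so each contains a $u$-open arm. These two arms are not joined in $G\setminus\{v\}$. By planar duality they are separated by two arms of sites in $U\setminus G$, and such sites are closed.
\end{proof}

An \emph{$m$-rectangle} is an axis-parallel rectangle with sides $m$ and $4m$. For such a rectangle $Q$, let $X(Q)$ be the least weight of a path in $Q$ joining its two short sides.

\begin{lemma}\label{lem:rect}
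For every $m$-rectangle $Q$ and $4\le k\le m/m_0$, we have
$$P\big(X(Q)>Ck^{3+\alpha'}b_m\big)\le C/k.$$
\end{lemma}

\begin{proof}
We write the proof for $Q=[0,4m]\times[0,m]$. Set
$$l=m/k,\qquad Q'=[-m,5m]\times[m/3,2m/3],\qquad U=[-2m,6m]\times[0,m].$$
By \ref{P2}, with probability at least $1-Ce^{-ck}$ there is an $r_l$-open long crossing $\gamma$ of $Q'$. Let $A$ be the part of $\gamma$ before it first enters $Q$, and let $A'$ be the part after it last leaves $Q$. The other closed sites of $\gamma$ link $A$ and $A'$ in $U$. Choose a minimal linking subset $Y$ of them.

The resulting path from $A$ to $A'$ contains a long crossing of $Q$ whose closed sites are in $Y$. Hence $X(Q)\le b_l|Y|$. By Lemma \ref{lem:arms}, each $v\in Y$ is a closed, $r_l$-open site of $Q'$ at which $\WW_{r_l}(v;l)$ occurs. By \ref{P3}, the expected number of such sites is at most
$$Cm^2r_l\pi_4(l)=Ck^2.$$
Markov's inequality gives $P(X(Q)>k^3b_l)\le C/k$. Finally, $b_l\le Ck^{\alpha'}b_m$ by \eqref{eq:potter}.
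\end{proof}

We now join such crossings into a route to infinity. At scale $m$, take the four $m$-rectangles that cover $B(2m)\setminus B(m)$, together with $[0,4m]\times[0,m]$. Let $H_m$ be the sum of $X(Q)$ over these five rectangles at each of the scales $m,2m,4m,\dots$. The union of the optimal crossings is connected and unbounded, and it contains a circuit around $B(m)$ in $B(2m)$. Consequently
\begin{equation}\label{eq:H}
\rho\le T(0,v)+H_m\qquad\text{and}\qquad T(K,\infty)\le H_m
\end{equation}
for every site $v\notin B(2m)$ and every open circuit $K$ around $B(2m)$.

\begin{lemma}\label{lem:H}
For $4\le k\le m/m_0$, we have $P(H_m>Ck^{3+\alpha'}b_m)\le C/k$.
\end{lemma}

\begin{proof}
Define $\epsilon\in(0,1)$ by $\epsilon(3+\alpha')=\alpha/2$. Apply Lemma \ref{lem:rect} at scale $2^jm$ with $2^{\epsilon j}k$ in place of $k$. The failure probabilities sum to at most $C/k$. If there is no failure, then \eqref{eq:potter} gives
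$$H_m\le C\sum_{j\ge0}k^{3+\alpha'}2^{\alpha j/2}\,2^{-\alpha j}b_m\le Ck^{3+\alpha'}b_m.\qedhere$$
\end{proof}

In particular, $\rho<\infty$ almost surely, and $H_m/b_m$ is tight as $m\to\infty$. Since $b_{Rn}/b_n\to R^{-\sigma}$, we also have
\begin{equation}\label{eq:far}
\lim_{R\to\infty}\limsup_{n\to\infty}P(H_{Rn}>\delta b_n)=0\qquad\text{for every }\delta>0.
\end{equation}

\section{The limiting metric}\label{sec:metric}

We first find the limit of the cost of passing directly between two large clusters. Then we show that geodesics use no other kind of step.

\subsection{Contacts}

A \emph{contact} of two distinct clusters is a closed site adjacent to both. Let $N_n(C,C')$ be the number of contacts of $C^n$ and $C'^n$.

Tile the plane by squares $q$ of rational side $\epsilon$. Let $\mu_n^\epsilon$ be the sum over these squares of the discrete measures in \ref{P5}, and let $\mu^\epsilon=\sum_q\mu^q$. Call the sites counted by $\mu_n^\epsilon$ \emph{important}. For distinct $C,C'\in\CC$ with diameters greater than $10\epsilon$, define
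\begin{equation}\label{eq:mu}
\mu(C,C')=\mu^\epsilon(C\cap C').
\end{equation}
The next lemma shows in particular that this does not depend on $\epsilon$.

\begin{lemma}\label{lem:contacts}
For distinct $C,C'\in\CC$, we have $r_nN_n(C,C')\to\mu(C,C')$ in probability. Moreover, for fixed $\epsilon$ and $R$, the expected number of closed sites in $B(Rn)$ adjacent to three clusters of diameter greater than $\epsilon n$ is $o(1/r_n)$.
\end{lemma}

\begin{proof}
It suffices to treat $C,C'\in\CC_{10\epsilon,R}$. For large $n$, every contact of $C^n$ and $C'^n$ is important. Indeed, the two clusters supply two open arms, and these are separated by two closed arms.

Fix $0<\iota<\epsilon$. Call an important site $v$ \emph{crowded} if some cluster of diameter greater than $9\epsilon n$ comes within $\iota n$ of $v$ but contains neither $v$ nor a neighbor of $v$. Such a cluster supplies an open arm disjoint from the four arms at $v$. By Reimer's inequality \cite{Reimer},
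$$P(v\text{ is crowded})\le\pi_4(\epsilon n)\,\pi_1(\iota n,\epsilon n).$$
So the expected $\mu_n^\epsilon$-mass of the crowded sites in $B(2Rn)$ is at most $C_{\epsilon,R}\,\iota^c$ for large $n$.

Let
$$f_\iota(z)=\Big(1-\tfrac2\iota\max\{\dist(z,C),\dist(z,C')\}\Big)_+.$$
Suppose that $n$ is large, $v$ is important but not crowded, and $f_\iota(v/n)>0$. Then each of $C^n$ and $C'^n$ contains $v$ or a neighbor of $v$. The clusters are distinct, so $v$ is closed and is a contact. Conversely, $f_\iota(v/n)\to1$ uniformly over contacts $v$, by Hausdorff convergence. Therefore $r_nN_n(C,C')$ and $\int f_\iota\,d\mu_n^\epsilon$ differ by at most the mass of the crowded sites plus $o(1)$. As $n\to\infty$ the integral tends to $\int f_\iota\,d\mu^\epsilon$, which decreases to $\mu^\epsilon(C\cap C')$ as $\iota\downarrow0$. This proves the first claim.

A closed site adjacent to three large clusters has four alternating arms and a further disjoint open arm, all reaching distance $\epsilon n/4$. By Reimer's inequality this has probability $o(\pi_4(n))$, which proves the second claim.
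\end{proof}

Let $w_n(C,C')$ be the least weight of a contact of $C^n$ and $C'^n$, or $\infty$ if there is none. Given the set of open sites, the variables $\omega_v-1/2$ at closed sites are independent and uniform on $(0,1/2)$. The conditional probability that they exceed $\lambda r_n$ at every contact is
$$(1-2\lambda r_n)^{N_n(C,C')}\to e^{-2\lambda\mu(C,C')}.$$
By the second claim of Lemma \ref{lem:contacts}, contacts shared by two pairs have a negligible effect. So, for any finite set of pairs, the smallest rescaled labels converge jointly in conditional law to the independent variables $E_{CC'}/2\mu(C,C')$. We extend the coupling to the labels so that this convergence holds in probability. Then \eqref{eq:rv} and the monotonicity of $\psi$ give
\begin{equation}\label{eq:edge}
w_n(C,C')/b_n\to W(C,C')\qquad\text{in probability, in }[0,\infty].
\end{equation}

\subsection{Geodesics avoid small clusters}

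Call $v$ a \emph{$(\Lambda,\delta)$-switch} if it is closed and $\Lambda r_n$-open, and $\WW_{\Lambda r_n}(v;\delta n)$ occurs.

\begin{lemma}\label{lem:sep}
Fix $\Lambda$, $R$, and $\delta<1$. Let $S_\epsilon$ be the event that any two $(\Lambda,\delta)$-switches in $B(Rn)$ are more than $\epsilon n$ apart. Then $\lim_{\epsilon\downarrow0}\liminf_{n\to\infty}P(S_\epsilon)=1$.
\end{lemma}

\begin{proof}
Take $\epsilon<\delta/8$. Suppose that $v$ and $v'$ are switches with $h\le|v-v'|<2h$, where $h\le\epsilon n$ is a power of two. Then both labels lie in $(1/2,1/2+\Lambda r_n]$, and the events
$$\WW_{\Lambda r_n}(v;h/3),\qquad\WW_{\Lambda r_n}(v';h/3),\qquad\WW_{\Lambda r_n}(v;4h,\delta n)$$
occur. For $h$ below a constant we omit the first two events. These conditions depend on disjoint sets of sites. By \ref{P3} and \ref{P1}, their joint probability is at most
$$Cr_n^2\pi_4(h)^2\pi_4(h,n)\le Cr_n^2\pi_4(h)\pi_4(n).$$
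There are at most $Cn^2h^2$ such pairs, so together they contribute at most $Cr_n/r_h$. Summing over $h$ and using \eqref{eq:potter} gives $P(S_\epsilon^c)\le C\epsilon^\alpha+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
For $C,C'\in\CC_{\epsilon,R}$, let $D^{\epsilon,R}(C,C')$ be the least $W$-length of a chain from $C$ to $C'$ in $\CC_{\epsilon,R}$. Define $T_n^{\epsilon,R}(C,C')$ in the same way using $w_n$. The family is finite, so \eqref{eq:edge} gives
\begin{equation}\label{eq:finite}
T_n^{\epsilon,R}(C,C')/b_n\to D^{\epsilon,R}(C,C')\qquad\text{in probability}.
\end{equation}
A chain yields a path of the same weight, so $T(C^n,C'^n)\le T_n^{\epsilon,R}(C,C')$.

Fix $\delta<1<R_0$ and $\eta>0$. We choose $M$, $R$, and $\epsilon$, in that order, so that the following three events each have probability at least $1-\eta$ for large $n$.

\begin{enumerate}[(a)]
\item Any two clusters in $B(R_0n)$ of diameter greater than $\delta n$ are within passage time $Mb_n$.

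To arrange this, put $m=\delta n/10$ and consider the $m$-rectangles with corners in $m\ZZ^2$ that meet $B(2R_0n)$. Their number is bounded. Their optimal crossings form a connected set that meets each such cluster. Lemma \ref{lem:rect} now provides $M$.

\item There is an open circuit around $B(R_0n)$ in $B(\sqrt R\,n)$, and a closed circuit around $B(2\sqrt R\,n)$ in $B(Rn)$. This holds for large $R$ by \ref{P2}.

\item The event $S_{2\epsilon}$ of Lemma \ref{lem:sep} occurs for $(\Lambda,\delta/3)$-switches in $B(Rn)$, where $\Lambda=(2M)^a$ and $\epsilon<\delta$.
\end{enumerate}

Suppose that these events occur. Let $C,C'\in\CC_{\delta,R_0}$, and let $\gamma$ be a geodesic from $C^n$ to $C'^n$. By (a) and \eqref{eq:rv}, every site of $\gamma$ is $\Lambda r_n$-open when $n$ is large. By (b), its closed sites lie in $B(\sqrt R\,n)$, and the clusters adjacent to them lie in $B(Rn)$. By Lemma \ref{lem:arms}, all its closed sites are $(\Lambda,\delta/3)$-switches. By (c), they are more than $2\epsilon n$ apart. Thus, between consecutive closed sites, $\gamma$ runs in a cluster of diameter greater than $\epsilon n$. These clusters are distinct, because $\gamma$ is a geodesic. So $\gamma$ follows a chain in $\CC_{\epsilon,R}$, and
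\begin{equation}\label{eq:equal}
T(C^n,C'^n)=T_n^{\epsilon,R}(C,C')\le Mb_n\qquad\text{for all }C,C'\in\CC_{\delta,R_0}.
\end{equation}

If $\epsilon'<\epsilon$ and $R'>R$, then $T\le T_n^{\epsilon',R'}\le T_n^{\epsilon,R}$, so these are all equal when \eqref{eq:equal} holds. By \eqref{eq:finite}, with probability at least $1-3\eta$ we have $D^{\epsilon',R'}=D^{\epsilon,R}\le M$ on $\CC_{\delta,R_0}$. Letting $\epsilon'\downarrow0$ and $R'\uparrow\infty$ shows that $D=D^{\epsilon,R}$ there, with the same probability. As $\eta$ is arbitrary, $T(C^n,C'^n)/b_n\to D(C,C')$. The same argument shows that $D(C,C')$ is finite and is attained by a chain. It is therefore positive when $C\ne C'$, and $D$ is a metric.

Given $\CC$ and $\mu$, the finite weights $W$ are independent and have continuous laws. There are countably many self-avoiding chains from $C$ to $C'$, so their finite lengths are almost surely distinct. This proves uniqueness. It also proves (ii): geodesics follow optimal chains for $w_n$ in a finite graph, and by \eqref{eq:edge} these eventually agree with the unique optimal chain for $W$.

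It remains to treat the distance to infinity. Fix $C$, and take $R_0$ so large that $C\subset B(R_0)$. For large $R$, with probability close to one there is an open circuit $K$ around $B(2R_0n)$ whose cluster is contained in $B(Rn)$. By \eqref{eq:circuit} and \eqref{eq:H},
$$T(C^n,K)\le T(C^n,\infty)\le T(C^n,K)+H_{R_0n}.$$
The cluster of $K$ corresponds to one of the finitely many members of $\CC_{1,R}$ not contained in $B(R_0)$. Hence
$$T(C^n,K)/b_n\ge\inf_{C'\not\subset B(R_0)}D(C,C')-o(1).$$
On the other hand, $T(C^n,K)\le T(C^n,C'^n)$ for large $n$ whenever $C'\not\subset B(2R)$. Choosing such a $C'$ almost optimally shows that $T(C^n,K)/b_n$ exceeds $D(C,\infty)$ by at most $o(1)$ in probability. Now let $R_0\to\infty$ and use \eqref{eq:far} to get $T(C^n,\infty)/b_n\to D(C,\infty)$. The limit is finite, because the upper bound above is tight for fixed $R_0$.

Finally, apply the convergence with $n/c$ in place of $n$. The rescaled clusters are dilated by $c$, and the rescaled passage times are multiplied by $b_n/b_{n/c}\to c^{-\sigma}$. This gives the scaling property.
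\end{proof}

\section{The explosion}\label{sec:explosion}

The idea is to replace a site by a small cluster near it. An open circuit around both makes them indistinguishable from far away, up to an additive constant.

\begin{proof}[Proof of Theorem \ref{thm:explosion}]
For $x\in\mathbb R^2$ and $j\ge1$, choose $C_{x,j}\in\CC$ contained in $B(x,2^{-j})$. Fix $\delta>0$. By \ref{P2}, except with probability $C(2^{-j}/\delta)^c$, there is an open circuit $K$ around $B(x_n,2^{1-j}n)$ in $B(x_n,\delta n)$. If $A$ lies outside $B(x_n,\delta n)$, then \eqref{eq:circuit} gives, for each fixed $i\ge j$ and large $n$,
\begin{equation}\label{eq:buse}
T(x_n,A)-\rho(x_n)=T(K,A)-T(K,\infty)=T(C^n_{x,i},A)-T(C^n_{x,i},\infty).
\end{equation}

Take $x=0$ and $A=C^n$, where $C\in\CC$ is at distance greater than $\delta$ from $0$. By Theorem \ref{thm:metric}, the values of $D(C_{0,i},C)-D(C_{0,i},\infty)$ at $i=j$ and $i=j+1$ differ with probability at most $C(2^{-j}/\delta)^c$. By the Borel--Cantelli lemma, they are eventually constant. Call this constant $\beta(C)$. Since $\delta$ is arbitrary, $\beta(C)$ is defined for every $C\in\CC$, and \eqref{eq:buse} shows that
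\begin{equation}\label{eq:beta}
\big(T(0,C^n)-\rho\big)/b_n\to\beta(C)\qquad\text{in probability}.
\end{equation}
The same argument, with one circuit around $x_n$ and another around $y_n$, proves (i) with
$$Z(x,y)=\lim_{j\to\infty}\big[D(C_{x,j},\infty)+D(C_{y,j},\infty)-D(C_{x,j},C_{y,j})\big].$$

For (ii), let $\BB_u$ be the closure of
$$\{0\}\cup\bigcup\{C\in\CC\colon\beta(C)\le-u\}.$$
By scaling, the probability that $\beta(C)=-u$ for some $C$ does not depend on $u>0$. There are only countably many $C$, so Fubini's theorem shows that this probability is zero.

Write $\Xi_n=\xi_{\rho-ub_n}$. By \eqref{eq:H} and \eqref{eq:far}, we have $\Xi_n\subset B(Rn)$ with probability close to one when $R$ is large. Also $0\in\Xi_n$ with probability tending to one, since $\rho>t_0$ almost surely. By \eqref{eq:beta}, each $C$ with $\beta(C)<-u$ satisfies $C^n\subset\Xi_n$ with probability tending to one. It follows that $\BB_u$ is compact. It also follows, by approximating $\BB_u$ with $0$ and finitely many clusters, that $\sup_{z\in\BB_u}\dist(z,\Xi_n/n)\to0$ in probability.

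For the other inclusion, fix $\delta>0$. Choose $\delta_1<\delta$ small and then $M$ large. With probability close to one, there is an open circuit $K$ around $B(\delta_1n)$ in $B(\delta n)$, and $T(K,\infty)\le Mb_n$ by \eqref{eq:H}. Let $w\in\Xi_n\setminus B(4\delta n)$. By \eqref{eq:circuit},
$$T(K,w)=T(0,w)-T(0,K)\le\rho-T(0,K)=T(K,\infty)\le Mb_n.$$
So a geodesic $\gamma$ from $K$ to $w$ is $\Lambda r_n$-open, where $\Lambda=(2M)^a$. It lies in $\Xi_n$, and hence in $B(Rn)$. By Lemma \ref{lem:arms}, its closed sites outside $B(w,\delta n)$ are $(\Lambda,\delta_1/2)$-switches. By Lemma \ref{lem:sep}, with probability close to one all such switches are more than $2\epsilon n$ apart, for a small $\epsilon<\delta/10$.

Therefore, while crossing $B(w,2\delta n)\setminus B(w,\delta n)$, the path $\gamma$ visits a cluster of diameter greater than $\epsilon n$. This cluster is contained in $\Xi_n$, so it is $C^n$ for some $C$ in the finite family $\CC_{\epsilon,R}$. By \eqref{eq:beta}, with probability tending to one every $C$ in this family with $C^n\subset\Xi_n$ has $\beta(C)<-u$. So all points of $\Xi_n/n$ are within $4\delta$ of $\BB_u$, with probability close to one. This proves the convergence in (ii). Self-similarity follows because $cb_n\sim b_{n'}$ for $n'=c^{-1/\sigma}n$, and $1/\sigma=4a/3$.

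For (iii), note that $\rho-T_n\ge ub_n$ exactly when $\Xi_n\not\subset B(n)$. By (ii), for all but countably many $u$ the probability of this event converges to
$$P\Big(\max_{z\in\BB_u}|z|>1\Big)=P\Big(u^{-1/\sigma}\max_{z\in\BB_1}|z|>1\Big)=P(\RR>u).\qedhere$$
\end{proof}

\section{Tail exponents}\label{sec:tails}

In terms of $\sigma$, the exponent in Theorem \ref{thm:tails} is
$$\kappa=\min\Big\{\frac1\sigma,\frac2{1+\sigma}\Big\}.$$
We first prove the corresponding upper bound for rectangles. Define
$$G(t)=\limsup_{m\to\infty}\ \sup_QP\big(X(Q)>tb_m\big),$$
where the supremum is over $m$-rectangles. Say that an exponent $\theta>0$ is \emph{valid} if there are $c,C>0$ with $G(t)\le Ce^{-ct^\theta}$ for all $t\ge0$.

\begin{lemma}\label{lem:boot}
Every $\theta<\kappa$ is valid. If $\sigma<1$, then $\kappa$ itself is valid.
\end{lemma}

\begin{proof}
Fix an integer $k\ge4$ and put $l=m/k$. The rectangle $Q=[0,4m]\times[0,m]$ contains $\lfloor k/4\rfloor$ disjoint horizontal strips of height $4l$. In the strip whose base is at height $h$, consider the $l$-rectangles
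\begin{align*}
&[2il,(2i+4)l)\times[h,h+l),&&0\le i\le2k-2,\\
&[2il,(2i+1)l)\times[h,h+4l),&&1\le i\le2k-2.
\end{align*}
There are at most $4k$ of them, and they split into three families of disjoint rectangles. Their long crossings together contain a long crossing of $Q$. Let $\Sigma$ be the sum of their crossing times, and let $p_k(y)$ be the limit superior as $m\to\infty$ of $P(\Sigma>yb_l)$, maximized over the position and orientation of the strip. The strips are independent and $b_l/b_m\to k^\sigma$, so
\begin{equation}\label{eq:rec}
G(2k^\sigma y)\le p_k(y)^{\lfloor k/4\rfloor}.
\end{equation}

Lemma \ref{lem:rect} gives $G(t)\le Ct^{-c}$. Hence $p_k(y)\le4kG(y/4k)\le1/2$ for $y=Ck^C$. By \eqref{eq:rec}, some positive exponent is valid.

Now suppose that $\theta\le1$ is valid. Let $Y_i$ be the crossing time of the $i$th rectangle in a strip, divided by $b_l$ and truncated at $2y$. Integrate the tail bound over $[0,2y]$ and use Fatou's lemma. This gives constants $c_1>0$ and $C_1>1$, independent of $k$ and $y$, such that $Ee^{c_1Y_i^\theta}\le C_1$ for all large $m$.

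If $\Sigma>yb_l$, then $\sum_iY_i^\theta\ge(\sum_iY_i)^\theta>y^\theta$. Apply Markov's inequality, then H\"older's inequality across the three families, and then independence within each family. We obtain
$$p_k(y)\le C_1^{4k}e^{-c_1y^\theta/3}.$$
This is at most $e^{-k}$ for $y=C_2k^{1/\theta}$ with a suitable constant $C_2$. So \eqref{eq:rec} yields
$$G\big(2C_2k^{\sigma+1/\theta}\big)\le e^{-k\lfloor k/4\rfloor}\qquad\text{for all }k\ge4.$$
Therefore $\theta'$ is valid, where
$$\frac1{\theta'}=\frac12\Big(\sigma+\frac1\theta\Big).$$

Start this iteration from a valid $\theta<\min\{1,1/\sigma\}$. If $\sigma\ge1$, the iterates increase to $1/\sigma=\kappa$. If $\sigma<1$, some iterate is at least $1$, so $1$ is valid. One more step from $\theta=1$ shows that $2/(1+\sigma)=\kappa$ is valid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tails}]
We prove the four bounds in turn.

\emph{Upper bound as $t\to\infty$.} By \eqref{eq:H}, $\rho-T_n\le H_{n/2}$. Fix $J$. Suppose that, for each $0\le j<J$, the five crossing times at scale $m=2^{j-1}n$ are at most $ct2^{\sigma j/2}b_m$. If $c$ is small, independently of $J$, then their sum is at most $tb_n/2$ for large $n$. The remaining scales contribute $H_{2^{J-1}n}$, which is negligible as $J\to\infty$ by \eqref{eq:far}. Hence
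$$P(\RR>t)\le5\sum_{j\ge0}G\big(ct2^{\sigma j/2}\big).$$
Lemma \ref{lem:boot} gives the required bounds.

\emph{Lower bound as $t\to\infty$.} Fix an integer $k$ and put $l=n/k$. Divide $B(3n)\setminus B(2n)$ into $k$ concentric annuli of width $l$. By \ref{P2} and the FKG inequality, each contains an $r_l$-closed circuit with probability at least $e^{-Ck}$. These events are independent. A path to infinity meets each such circuit after leaving $B(n)$, and pays at least $b_l\sim k^\sigma b_n$ there. Using one annulus, or all of them, gives
$$P(\RR\ge k^\sigma/2)\ge e^{-Ck},\qquad P(\RR\ge k^{1+\sigma}/2)\ge e^{-Ck^2}.$$
Thus $P(\RR>t)\ge e^{-Ct^\kappa}$ for large $t$.

\emph{Upper bound as $t\to0$.} Suppose that $\rho-T_n<b_{kn}$. Follow a geodesic from $0$ to $B(kn)^c$. The sites that come after its first site outside $B(n)$ have total weight less than $b_{kn}$, so they are all $r_{kn}$-open. By \ref{P2}, such an arm exists with probability at most $C\pi_1(2n,kn)$. Therefore
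$$P(\RR<k^{-\sigma}/2)\le k^{-5/48+o(1)}.$$

\emph{Lower bound as $t\to0$.} With probability at least $c\pi_1(n/2,2kn)$, there is an open circuit around $B(n/2)$ in $B(n)$ that is joined by an open path to $B(2kn)^c$. By Lemma \ref{lem:H}, there is a constant $M$ with $P(H_{kn}\le Mb_{kn})\ge1/2$. Both events are decreasing in the labels, so they are positively correlated. On their intersection, \eqref{eq:H} gives $\rho-T_n\le Mb_{kn}$. Therefore
$$P(\RR\le2Mk^{-\sigma})\ge k^{-5/48+o(1)}.$$
Since $5/(48\sigma)=5a/36$, this completes the proof.
\end{proof}

\section{The frog model}\label{sec:frog}

In this section percolation is on the edges of $\ZZ^2$, and closed paths are dual paths. Section \ref{sec:crossing} used only \ref{P2}, the second bound in \ref{P3}, and \eqref{eq:potter}. The first two hold on $\ZZ^2$ \cite{Kes,DSV}. So does \eqref{eq:potter} when $\psi(u)\asymp u$, by quasi-multiplicativity and the standard bound $\pi_4(n,kn)\ge ck^{-2+c}$ \cite{Nolin}. Lemma \ref{lem:H} and \eqref{eq:H} therefore hold for such edge weights, with the same proofs and with $b_n\asymp r_n$. Those proofs use only edges with labels near $1/2$, so infinite weights are allowed.

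The comparison with first passage percolation in \cite{Junge} requires frogs at both ends of an edge to cross it, which corresponds to $a=2$. To get the correct order, we need a comparison with $a=1$.

\begin{proof}[Proof of Theorem \ref{thm:frog}]
We begin with the upper bound. Single out one frog at each vertex $x$. For a neighbor $y$, let $s_{xy}$ be that frog's first holding time if its first jump is to $y$, and let $s_{xy}=\infty$ otherwise. Then $P(s_{xy}\le t)=(1-e^{-t})/4$.

For small $\iota$, with probability close to one there is an open circuit $K$ around $B(\iota n)$ in $B(n)$. Choose it as a function of the percolation configuration, and condition on this configuration. The activated set is connected, so $K$ is activated by time $\tau_n$. For $L>n$, let $S_L$ be the least cost of a path from $K$ to $B(L)^c$, where an open edge costs nothing and a closed edge traversed from $x$ to $y$ costs $s_{xy}$. Then $\tau_L-\tau_n\le S_L$.

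We make the costs independent, one vertex at a time, as in \cite{McD}. A self-avoiding path leaves $x$ at most once. So, given all the variables at other vertices, the event $\{S_L\le t\}$ is either certain or has the form $\bigcup_y\{s_{xy}\le c_y\}$ with each $c_y<\infty$. The events in this union are disjoint. Replacing the four variables at $x$ by independent ones with the same marginals therefore cannot increase $P(S_L\le t)$.

Once all directed costs are independent, explore outward from $K$ in order of cost. Each edge is then examined only from the endpoint that is reached first. So the law of $S_L$ is unchanged if the two directions of each edge share one cost. This is first passage percolation with
$$F(t)=\tfrac12+\tfrac18(1-e^{-t}),\qquad\psi(u)\sim8u.$$
Letting $L\to\infty$, we find that $\tau_\infty-\tau_n$ is stochastically dominated by $T(K,\infty)\le H_{\iota n/2}$. Lemma \ref{lem:H} gives the upper bound.

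For the lower bound, fix a large $R$ and a small $\iota$, and put $s=\iota r_n$. Call an edge \emph{used} if a frog starting in $B(Rn)$ traverses it during the first $s$ units of its walk. By \eqref{eq:potter}, $r_n\le Cn^{-\alpha}$. So there is a constant $J$ such that, with probability tending to one, none of these frogs makes more than $J$ jumps in that time.

A given frog performs exactly a given walk of $j$ steps with probability at most $(s/4)^j$. For one frog, these events over all walks with $1\le j\le J$ are disjoint and have total probability at most $1/2$. They are therefore dominated by independent events of probabilities $2(s/4)^j\le s^j$. For each frog and each such walk, attach to each step an independent coin that shows heads with probability $s$. The walk's event is dominated by the event that all its coins show heads. Each edge carries a bounded number of coins. Hence, apart from an event of vanishing probability, the edges that are open or used are dominated by percolation with parameter $1/2+Cs$.

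Choose $\iota$ so small that $Cs\le r_{Rn}$, using \eqref{eq:potter}. By \ref{P2}, with probability at least $1-CR^{-c}-o(1)$ there is a dual circuit around $B(2n)$ in $B(Rn)$ that crosses only closed, unused edges.

No vertex outside this circuit is activated until a frog crosses it. A frog that started in $B(Rn)\setminus B(n)$ wakes no earlier than $\tau_n$, so it cannot cross by time $\tau_n+s$. A frog that started in $B(n)$ is in $B(n+1)$ at time $\tau_n$. By the strong Markov property, with probability tending to one none of these $O(n^2)$ frogs makes $n/2$ jumps in the next $s$ units of time. Therefore $\tau_\infty-\tau_n\ge\iota r_n$ with probability at least $1-CR^{-c}-o(1)$.
\end{proof}

\end{document}
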